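\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\GL{\operatorname{GL}}
\def\Sp{\operatorname{Sp}}
\def\Ind{\operatorname{Ind}}
\def\Eis{\operatorname{Eis}}
\def\Aut{\operatorname{Aut}}
\def\Gal{\operatorname{Gal}}
\def\sgn{\operatorname{sgn}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\K{{\mathbb K}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bG{{\mathbf G}}
\def\cP{{\mathcal P}}
\def\cY{{\mathcal Y}}
\def\fz{{\mathfrak z}}
\def\eps{\varepsilon}
\def\BW{{\rm BW}}

\title[Factorization of the Betti--Whittaker periods]{Factorization of the Betti--Whittaker periods for $\GL_n$ and period relations under duality}
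\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every regular algebraic cuspidal automorphic representation of $\GL_n$ over $\Q$ we attach automorphic counterparts of all of Yoshida's period invariants, and we prove that each of them satisfies the motivic relation under duality. The Betti--Whittaker period is a product of the fundamental invariants, so Chen's period relation holds factor by factor. The invariants are characterized by Deligne's formula for critical Rankin--Selberg $L$-values. We impose no further regularity, no self-duality and no non-vanishing hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behaviour of automorphic periods under passage to the contragredient. We first describe the motivic picture. Let $M$ be a regular pure motive over $\Q$ of rank $n$, with period matrix $X_M$. Put $r=\lfloor n/2\rfloor$, and let $d^\pm$ be the dimensions of the eigenspaces of complex conjugation on the Betti realization. Yoshida \cite{Yoshida} attaches to $M$ the invariants $f(X_M)$, where $f$ is an \emph{admissible polynomial}. Up to a scalar, $f$ is determined by its type $\{(a_1,\dots,a_n);(k^+,k^-)\}$, and types add under multiplication. For $n\geq2$ the admissible polynomials form the free commutative monoid on
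\begin{align*}
&f_i\quad(0\leq i\leq r-1),&&\text{of type }\{(2^i,1^{n-2i},0^i);(1,1)\},\\
&f^+,\ f^-,&&\text{of types }\{(1^{d^+},0^{d^-});(1,0)\},\ \{(1^{d^-},0^{d^+});(0,1)\}.
\end{align*}
Here exponents denote repetition, $f_0=\det$, and we put $f_r=f^+f^-$. For $n=1$, one of $f^\pm$ is $\det$ and the other is $1$. Let $f\mapsto f^\vee$ be the involution that exchanges $f^+$ and $f^-$ and fixes the $f_i$. With $\delta(M)=\det X_M$, one has \cite[Lemma 5.1]{Chen}
\begin{equation}\label{E:motivic}
f^\vee(X_{M^\vee})=\delta(M)^{-k^+-k^-}\cdot f(X_M)\quad\text{for every admissible }f.
\end{equation}

Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A)$. Its Betti--Whittaker period $p(\Pi,\eps)$ is expected to correspond to
\[
f_\BW^\eps=f_1\cdots f_{r-1}\cdot\begin{cases}f^\eps&\text{if $n$ is even},\\ f^+f^-&\text{if $n\geq3$ is odd},\end{cases}
\]
with $f_\BW^\eps=1$ for $n=1$; see \cite{HN}. Chen \cite[Theorem 1.1]{Chen} proved the automorphic form of (\ref{E:motivic}) for this polynomial, namely
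\begin{equation}\label{E:Chen}
p(\Pi,\eps)=G(\omega_\Pi)^{n-1}\cdot p(\Pi^\vee,\eps)\quad\text{in }(\Q(\Pi)\otimes\C)^\times/\Q(\Pi)^\times,
\end{equation}
when $\Pi_\infty$ is sufficiently regular. Jin, Liu and Sun \cite{JLS26}, and independently Castellano, Chen, Darshan and Raghuram \cite{CCDR}, have removed the regularity assumption and treated all number fields. The first of these papers also allows certain isobaric representations. These results concern the period as a whole and do not separate the factors of $f_\BW^\eps$.

We prove the automorphic form of (\ref{E:motivic}) for \emph{every} admissible $f$. Most of the work lies in constructing the invariants, since in general neither a motive nor a Shimura variety is available.

\subsection{Main results}\label{SS:intro}

Write $\Pi(t)=\Pi\otimes|\det|^t$. It is convenient to replace $\Pi$ by $\pi=\Pi(\frac{n-1}{2})$, whose $L$-function is that of the conjectural motive. We call such a $\pi$ a \emph{cuspidal block} of rank $n$. We put ${}^\sigma\pi=({}^\sigma\Pi)(\frac{n-1}2)$, $\Q(\pi)=\Q(\Pi)$ and $p(\pi,\eps)=p(\Pi,\eps)$. The parameter of $\pi_\infty$ is
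\begin{equation}\label{E:parameter}
\bigoplus_{i=1}^r\Ind_{\C^\times}^{W_\R}\bigl(z^{x_i}\bar z^{x_{n+1-i}}\bigr)\ \oplus\ \sgn^\nu|\ |^{x_{r+1}},
\end{equation}
where the last term occurs only for odd $n$. The \emph{exponents} $x_1>\dots>x_n$ are integers, symmetric about the \emph{centre} $c(\pi)\in\frac12\Z$.

The \emph{members} of $\pi$ are the \emph{segments} $[x_{n+1-i},x_i]$ for $1\leq i\leq r$ and, for odd $n$, the \emph{point} $x_{r+1}$. The point carries the sign $\eps(\pi)=(-1)^{\nu+x_{r+1}}$. Define $d^\pm(\pi)$, with sum $n$, by $d^+-d^-=0$ for even $n$ and $d^+-d^-=\eps(\pi)$ for odd $n$. Let $\cY(\pi)$ be the corresponding monoid of admissible polynomials, and put
\[
\delta(\pi)=(2\pi\sqrt{-1})^{n\,c(\pi)}\,G(\omega_\pi).
\]

For a member $\Delta$ let $\Delta^*=\frac12-\Delta$ be its reflection. Two intervals or points are \emph{nested} if one lies in the interior of the other. We call a pair $(\pi,\tau)$ \emph{critical} if $s=0$ is critical for $L(s,\pi\times\tau)$. By the shape of the $\Gamma$-factors, this amounts to two conditions.
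\begin{itemize}
\item If $\Delta$ and $\Delta'$ are members of $\pi$ and $\tau$, not both points, then $\Delta$ and $\Delta'^*$ are nested.
\item If $\pi$ and $\tau$ have points $x$ and $y$, then $\eps(\pi)\eps(\tau)$ is $1$ if $x+y>0$, and $-1$ otherwise.
\end{itemize}
For a critical pair, a segment $\Delta'$ of $\tau$ has \emph{position} $i$ if exactly $i$ segments of $\pi$ contain $\Delta'^*$. Let $f_{\pi,\tau}\in\cY(\pi)$ be the product of one factor $f_i$ for each segment of $\tau$ in position $i$, and of $f^{\eps(\tau)}$ if $\tau$ has a point. Its type is given by
\begin{equation}\label{E:type}
a_i=\#\{\text{exponents $y$ of $\tau$}: x_i+y>0\},\qquad k^\pm=d^\pm(\tau).
\end{equation}
If motives $M$ and $M'$ have the archimedean types of $\pi$ and $\tau$, then Yoshida's computation \cite[Proposition 12]{Yoshida} of Deligne's period reads
\begin{equation}\label{E:Yoshida}
c^+(M\otimes M')=f_{\pi,\tau}(X_M)\cdot f_{\tau,\pi}(X_{M'}).
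\end{equation}
In this paper $L$-functions do not include their archimedean factors.

\begin{thm}\label{T:main}
One can attach to every cuspidal block $\pi$ a multiplicative map
\[
\cY(\pi)\longrightarrow(\Q(\pi)\otimes\C)^\times/\Q(\pi)^\times,\qquad f\longmapsto f(\pi),
\]
with $\det(\pi)=\delta(\pi)$, in such a way that the following hold.
\begin{enumerate}
\item \emph{(Duality)} For every admissible $f$ of type $\{\underline a;(k^+,k^-)\}$,
\[
f^\vee(\pi^\vee)=\delta(\pi)^{-k^+-k^-}\cdot f(\pi).
\]
\item \emph{(Factorization)} Let $\eps=\pm1$, with $\eps=\eps(\pi)$ if $n$ is odd. There is $C(\pi_\infty,\eps)\in\C^\times/\Q^\times$, depending only on $\pi_\infty$, $\eps$ and the generator of relative Lie algebra cohomology used to define the period, such that
\[
p(\pi,\eps)=C(\pi_\infty,\eps)\cdot f_\BW^\eps(\pi).
\]
\item \emph{(Critical values)} For every critical pair $(\pi,\tau)$ of cuspidal blocks and every $\sigma\in\Aut(\C)$,
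\[
\sigma\left(\frac{L(0,\pi\times\tau)}{f_{\pi,\tau}(\pi)\,f_{\tau,\pi}(\tau)}\right)=\frac{L(0,{}^\sigma\pi\times{}^\sigma\tau)}{f_{\pi,\tau}({}^\sigma\pi)\,f_{\tau,\pi}({}^\sigma\tau)}.
\]
\end{enumerate}
The maps are uniquely determined by \emph{(3)} and the condition $\det(\pi)=\delta(\pi)$.
\end{thm}

\begin{rmk}
The constant in (2) can be made equal to $1$ by rescaling the generator. The case $f=f_\BW^\eps$ of (1) gives back (\ref{E:Chen}) for all $\Pi$ (Corollary \ref{C:Chen}). Since $\tau$ may be replaced by $\tau(t)$, assertion (3) covers every critical point. Central points and pairs of odd ranks are included.
\end{rmk}

\begin{rmk}
Like (\ref{E:motivic}), the theorem is over $\Q$; other base fields are not treated here. We also do not prove that $f(\pi)$ is a period of a motive. Granting the existence of the motives, that statement is equivalent to Deligne's conjecture for their tensor products (\S\,\ref{S:Deligne}).
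\end{rmk}

The functional equation dualizes both factors of a Rankin--Selberg product. The theorem allows us to dualize one factor only, whatever the relative position of the two infinity types.

\begin{corollary}\label{C:one-sided}
Let $(\pi,\tau)$ be a critical pair of cuspidal blocks of ranks $n$ and $n'$, with $nn'$ even and $L(0,\pi\times\tau)\neq0$. Let $\xi$ be an algebraic Hecke character with exponent $2c(\pi)$ and sign $\eps(\xi)=(-1)^{n+1}$. Then
\[
\frac{L(0,(\pi^\vee\otimes\xi)\times\tau)}{G(\xi^{nn'/2}\omega_\pi^{-n'})\cdot L(0,\pi\times\tau)}
\]
is algebraic and $\Aut(\C)$-equivariant.
\end{corollary}

The method has several sources. Mahnkopf \cite{Mahnkopf} paired a cuspidal class on $\GL_N$ with an Eisenstein class on $\GL_{N-1}$. Over CM-fields, Grobner and Harris \cite{GH} and Lin \cite{Lin} used this to factor Whittaker periods of conjugate self-dual representations, under regularity or non-vanishing assumptions. Chen \cite{ChenRatios} used non-tempered Eisenstein classes to compare $L$-values of representations with equal archimedean components, when $nn'$ is even and the infinity types are sufficiently regular. We follow that strategy of comparison. We fix the archimedean constants by means of CM forms, in the spirit of \cite{GL}.

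Two further ingredients are needed. The first is an algebraicity theorem for $\GL_N\times\GL_{N-1}$ in which \emph{both} classes are Eisenstein. The second is a non-vanishing theorem for central values. It is needed because, when $x_i-x_{i+1}=1$, only central values involve $f_i(\pi)$.

In \S\,\ref{S:BW} we study the Eisenstein classes. The two ingredients are proved in \S\,\ref{S:RS}. In \S\,\ref{S:proof} we construct the invariants and prove the results above. In \S\,\ref{S:Deligne} we compare them with Deligne's conjecture.

\subsection{Notations}

We keep the conventions of \cite{Chen} for the additive character $\psi$, the Gauss sums $G(\chi)$, the spaces $\mathcal S_n$, the degree $b_n=\lfloor n^2/4\rfloor$ and the generators of relative Lie algebra cohomology. For $\sigma\in\Aut(\C)$, define $u_\sigma\in\widehat\Z^\times$ by $\sigma(\psi(x))=\psi(u_\sigma x)$ for $x\in\A_f$. Then $\sigma(G(\chi))={}^\sigma\chi(u_\sigma)G({}^\sigma\chi)$. The action on finite Whittaker functions is
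\[
t_\sigma W(g)=\sigma\bigl(W(d_ng)\bigr),\qquad d_n={\rm diag}(u_\sigma^{1-n},\dots,u_\sigma^{-1},1).
\]

Put $\cP=(\overline\Q\otimes\C)^\times/\overline\Q^\times$. Suppose a quantity is attached to some representations and is non-zero for all their conjugates. The family of its values at these conjugates defines an element of $\cP$. Two quantities are equal in $\cP$ exactly when their ratio is $\Aut(\C)$-equivariant. By Hilbert's Theorem 90, the invariants of $\Gal(\overline\Q/\E)$ in $\cP$ are $(\E\otimes\C)^\times/\E^\times$.

We put $\K=\Q(\sqrt{-1})$. The \emph{support} of a representation of $\GL_n(\Q_p)$ means its supercuspidal support, regarded as a multiset.

\section{Betti--Whittaker periods for isobaric sums}\label{S:BW}

\subsection{Blocks}

A \emph{block} is an isobaric automorphic representation whose archimedean parameter has the form (\ref{E:parameter}). Its cuspidal constituents are cuspidal blocks with a common centre. We conjugate a block by conjugating its constituents. The notions of \S\,\ref{SS:intro} that depend only on archimedean components apply to all blocks.

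Let $(\pi,\tau)$ be a critical pair of blocks, of ranks $n$ and $n'$. In the unitary normalization, $L(0,\pi\times\tau)$ is the value at $c(\pi)+c(\tau)$. We call the pair \emph{central} if this number is $\frac12$. The value is always finite. By \cite{JS,Shahidi} and the functional equation, it is non-zero if the pair is not central. If it is non-zero for all conjugates of the pair, then \cite[Theorem 3.2]{Chen} gives
\begin{equation}\label{E:FE}
L(0,\pi\times\tau)=C\cdot G(\omega_\pi)^{n'}G(\omega_\tau)^{n}\cdot L(1,\pi^\vee\times\tau^\vee)\quad\text{in }\cP,
\end{equation}
where $C\in\C^\times$ depends only on $\pi_\infty$ and $\tau_\infty$.

\subsection{Eisenstein classes}

Let $A=(\pi_1,\dots,\pi_k)$ be a sequence of blocks of ranks $n_a$, with $c(\pi_1)\geq\dots\geq c(\pi_k)$. Put $N=\sum n_a$ and $m_a=n_1+\dots+n_{a-1}$. We call $A$ a \emph{nested sequence} if:
\begin{itemize}
\item any two of its members, not both points, are nested;
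\item it has at most two points, and if it has two, they are distinct and have opposite signs;
\item no two cuspidal constituents $\rho,\rho'$ satisfy $\rho\cong\rho'(1)$.
\end{itemize}
The \emph{chain} of $A$ is the set of its members, except that two points are replaced by the segment joining them. If $A$ has a point, its \emph{permissible} sign is that of the first point. Otherwise both signs are permissible. For permissible $\eps$ put $\eps_a=(-1)^{m_a}\eps$.

Let $I(A)$ be the normalized induction of $\bigotimes_a\pi_a$ from the standard parabolic subgroup $P$, twisted by $|\det|^{(1-N)/2}$. It is the unnormalized induction of $\bigotimes_a\Pi_a$, where $\Pi_a=\pi_a(\frac{1-n_a}2-m_a)$. We realize each $\Pi_a$ by Eisenstein series.

The archimedean factors attached to two nested members induce irreducibly \cite{SV}, so they may be interchanged. If $A$ has at most one point, then $J=I(A)_\infty$ is irreducible. If it has two, then $I(A)_\infty\cong D\times(\chi_1\times\chi_2)$, where $D$ collects the segments. The principal series $\chi_1\times\chi_2$ has a discrete series submodule $D'$ with finite-dimensional quotient, and we put $J=D\times D'$. In both cases $J$ is an irreducible generic cohomological representation as in \cite[\S\,1.1]{JLS25}, and the Jacquet integral is non-zero on it.

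Let $V$ be the rational representation of $\GL_N$ with which $J$ has cohomology. The $\eps$-part of $H^{b_N}(\mathfrak g_N,K_N^\circ;J\otimes V)$ is a line, and we fix a generator. We write $[A]$ for the generalized eigenspace of the unramified Hecke operators belonging to $I(A)$.

\begin{lemma}\label{L:Eis}
The Eisenstein series $E$ is holomorphic on $I(A)$. With the chosen generator it induces an isomorphism
\[
\Eis_A:I(A)_f\longrightarrow H^{b_N}(\mathcal S_N,V_\C)[\eps][A].
\]
\end{lemma}

\begin{proof}
Let $\rho_1,\rho_2,\dots$ be the cuspidal constituents, in order. They are pairwise distinct, and they define a point of the closed positive chamber. The normalized intertwining operators are holomorphic there \cite[\S\,I.10]{MW89}. So are the normalizing factors. Indeed, for $i<j$ the completed $L$-function of $\rho_i\times\rho_j^\vee$ is non-zero at $1$, and it is finite at $0$ because $\rho_i\not\cong\rho_j,\rho_j(1)$. Hence $E$ is holomorphic.

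By \cite[Theorem 1.4]{FS}, the automorphic forms with this cuspidal support are spanned by the derivatives of $E$ at this point. Their constant terms show that they form a module isomorphic to $\Ind(\bigotimes\rho_i\otimes\C[\mathfrak a])(\frac{1-N}2)$. Here $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup modulo that of $\GL_N$. By Franke's theorem \cite{Franke} and strong multiplicity one for isobaric sums \cite{JS}, the relative Lie algebra cohomology of this module is $H^\bullet(\mathcal S_N,V_\C)[A]$.

We compute it as in \cite[Theorem III.3.3]{BW}. A single Kostant representative $w$ contributes. Its length is the number of pairs of exponents $x>x'$ with $x$ in an earlier constituent than $x'$. Two segments in different constituents contribute $2$ to this number. A segment and a point contribute $1$, and so do two points. It follows that
\[
\ell(w)+\sum_ib_{{\rm rank}\,\rho_i}=b_N.
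\]
The cohomology of $I(A)$ is that of the Levi subgroup, shifted by $\ell(w)$ and tensored with $\wedge^\bullet\mathfrak a^*$. Passing to $\C[\mathfrak a]$ replaces this last factor by its part of degree zero. So both cohomologies begin in degree $b_N$, and they agree in that degree. Moreover, the $\eps$-part for $I(A)_\infty$ is a line.

It remains to see that the line for $J$ maps onto this line when $A$ has two points. By naturality of the same formula, it suffices to treat $D'\subset\chi_1\times\chi_2$. There the map on $H^1$ is onto, since the finite-dimensional quotient has no $H^1$.
\end{proof}

For a single block $\pi$, the module $I(A)_f$ is irreducible and generic. The lemma then shows that the usual definition of $p(\pi,\eps)$ in \cite[\S\,2.3]{Chen} applies to all blocks. For a nested sequence we put
\begin{equation}\label{E:pA}
p(A,\eps)=\prod_ap(\pi_a,\eps_a)\cdot\prod_{a<b}G(\omega_{\pi_b})^{n_a}\,L(1,\pi_a\times\pi_b^\vee).
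\end{equation}
Let $E^*$ and $\Eis_A^*$ denote $E$ and $\Eis_A$ multiplied by the non-zero number $\prod_{a<b}L(1,\pi_a\times\pi_b^\vee)$. By the formula for the Whittaker coefficients of Eisenstein series \cite{Shahidi}, the Whittaker function of $E^*(v\otimes\phi)$ is $W_vW_\phi$. Here $W_v$ is the archimedean Jacquet integral. The function $W_\phi$ is the product over $p$ of the local Jacquet integrals, each multiplied by $\prod_{a<b}L_p(1,\pi_a\times\pi_b^\vee)$.

The next lemma is a variant of results in \cite{Mahnkopf,GH,ChenRatios}.

\begin{lemma}\label{L:pA}
For $\sigma\in\Aut(\C)$ there is a $\sigma$-linear isomorphism $\phi\mapsto\phi^\sigma$ from $I(A)_f$ to $I({}^\sigma\!A)_f$ such that
\[
t_\sigma W_\phi=W_{\phi^\sigma},\qquad
\sigma\left(\frac{\Eis_A^*(\phi)}{p(A,\eps)}\right)=\frac{\Eis^*_{{}^\sigma\!A}(\phi^\sigma)}{p({}^\sigma\!A,\eps)}.
\]
Here the generator is scaled in a way that depends only on the archimedean components.
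\end{lemma}

\begin{proof}
Regard $\phi$ as a function with values in the tensor product of the Whittaker models of the $\Pi_{a,f}$. Let $t_\sigma\phi$ be obtained by applying $t_\sigma$ to its values.

The $\eps$-part of the cohomology of the Borel--Serre face of $P$ is induced from a sum, over Kostant representatives, of tensor products of $\eps$-parts of cohomology groups of the $\mathcal S_{n_a}$. This decomposition is defined over $\Q$ \cite[Chapter 4]{HR}. Restriction to the face is computed by the constant term. The constant term of $E(v\otimes\phi)$ is $v\otimes\phi$ plus terms with other infinitesimal characters for the Levi subgroup. So, for a suitable scaling of the generator, one Kostant component of the restriction of $\Eis_A(\phi)$ is obtained by applying the Betti--Whittaker maps of the $\Pi_a$ to the values of $\phi$.

By Lemma \ref{L:Eis}, this component determines a class in the $[\eps][A]$-part, and $\sigma$ carries that part to the $[\eps][{}^\sigma\!A]$-part. Twisting by $|\det|$ is a rational operation that reverses the sign, so $p(\Pi_a,\eps)=p(\pi_a,\eps_a)$. Therefore
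\[
\sigma\left(\frac{\Eis_A(\phi)}{\prod_ap(\pi_a,\eps_a)}\right)=\frac{\Eis_{{}^\sigma\!A}(t_\sigma\phi)}{\prod_ap({}^\sigma\pi_a,\eps_a)}.
\]

A $p$-adic Jacquet integral stabilizes over large compact open subgroups, so it is a finite sum. The local $L$-factors are equivariant by \cite[Lemma 3.1]{Chen}. The Weyl element in the integral reverses the order of the blocks, and it conjugates $d_N$ to the matrix with diagonal blocks $u_\sigma^{-m_a}d_{n_a}$. Hence $t_\sigma W_\phi=W_{\phi^\sigma}$ for
\[
\phi^\sigma=\prod_a{}^\sigma\omega_{\pi_a}(u_\sigma)^{-m_a}\cdot t_\sigma\phi.
\]
This scalar is accounted for by the factor $\prod_aG(\omega_{\pi_a})^{m_a}$ in (\ref{E:pA}).
\end{proof}

\section{Rankin--Selberg $L$-values for isobaric sums}\label{S:RS}

\subsection{Algebraicity for two Eisenstein classes}

Let $A$ and $B$ be nested sequences of ranks $N$ and $N-1$. List their exponents as $x_1>\dots>x_N$ and $y_1>\dots>y_{N-1}$. We call $(A,B)$ \emph{balanced} if
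\[
x_1>\tfrac12-y_{N-1}>x_2>\dots>x_{N-1}>\tfrac12-y_1>x_N
\]
and if $A$ and $B$ have a common permissible sign $\eps$. This sign is then unique, and each pair $(\pi,\tau)$ with $\pi\in A$ and $\tau\in B$ is critical. Let $L(s,A\times B)$ be the product of the $L$-functions of these pairs. Let $\omega_B$ be the product of the central characters of the blocks in $B$.

We call $(A,B)$ \emph{disjoint at $p$} if, for every cuspidal constituent $\rho$ of $A$, neither the support of $\rho_p$ nor that of $\rho_p(-1)$ is contained in the sum of the supports of the $\tau_p^\vee$ for $\tau\in B$. Both conditions are stable under $\Aut(\C)$.

\begin{thm}\label{T:RS}
Let $(A,B)$ be balanced, and disjoint at some prime $p$. There is $C\in\C^\times$, depending only on the archimedean components of the two sequences, such that
\[
\frac{L(0,A\times B)}{C\cdot G(\omega_B)\cdot p(A,\eps)\cdot p(B,\eps)}
\]
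is $\Aut(\C)$-equivariant.
\end{thm}

The period integral of two Eisenstein series diverges in general; Ichino and Yamana \cite{IY} regularize it analytically. Here we remove the relevant boundary terms by an argument of Manin--Drinfeld type.

\begin{proof}
Embed $H=\GL_{N-1}$ in the upper left corner of $\GL_N$. Let $\mathcal Q$ be the set of upper and lower block triangular parabolic subgroups with Levi subgroup $\GL_k\times\GL_{N-k}$, for $0<k<N$.

\emph{Step 1. An element of the Bernstein centre.}
In the Bernstein variety of $H(\Q_p)$, consider the supports that contain the support of $\rho_p(\frac{1-N}2\pm\frac12)$ for some constituent $\rho$ of $A$. They form a closed subset. By disjointness, it does not contain the support of the contragredient of $I(B)_p(N-2)$. Choose $\fz$ in the Bernstein centre \cite{BD} of $H(\Q_p)$ that vanishes on this subset and takes the value $1$ at that support.

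Let $Q\in\mathcal Q$, and let $\mathcal R$ be a union of finite length representations of its Levi subgroup over $\Q_p$. Assume that the $\GL_k$-support of each irreducible subquotient contains the support of some $\rho_p(\frac{1-N}2)$. We claim that, for normalized induction,
\begin{equation}\label{E:kill}
F\in\Ind_{Q(\Q_p)}^{\GL_N(\Q_p)}\mathcal R\quad\Longrightarrow\quad\fz^jF=0\ \text{ on }Q(\Q_p)H(\Q_p)\ \text{ for large }j.
\end{equation}
Indeed, restriction to $H(\Q_p)$ is an equivariant map to the normalized induction from $Q\cap H$ of $\mathcal R\otimes\delta_Q^{1/2}\delta_{Q\cap H}^{-1/2}$. The twisting character is $|\det|^{\pm1/2}$ on $\GL_k$. On this induced module, $\fz$ acts through its pull-back to the Bernstein centre of $\GL_k\times\GL_{N-1-k}$. The function $F$ takes finitely many values on $H(\Z_p)$. They are killed by a power of the ideal of a finite set of $\GL_k$-supports. The pull-back of $\fz$ vanishes on the fibres over this set, which proves (\ref{E:kill}).

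\emph{Step 2. A rational pairing.}
Fix a large finite set $S$ of primes containing $p$. Let $K$ run over the neat levels that are maximal outside $S$. Let $\overline X$ be the Borel--Serre compactification \cite{BS} of $X=\mathcal S_N/K$. The closed face of $Q\in\mathcal Q$ is $Q(\Q)\backslash(\overline{e(Q)}\times\GL_N(\A_f))/K$. Let $Z_Q$ be the union of its components represented by elements $g$ with $g_p\in Q(\Q_p)H(\Q_p)$, and put $Z=\bigcup_QZ_Q$. In the limit over $K$ we have an exact sequence
\[
H^{b_N-1}(Z,V)\longrightarrow H^{b_N}(\overline X,Z;V)\longrightarrow H^{b_N}(X,V).
\]
It is defined over $\Q$. It is equivariant for $H(\Q_p)$ and for the Hecke operators outside $S$. These operators act locally finitely, so the sequence of $[A]$-parts over $\C$ is also exact.

Put $Y=H(\Q)\backslash H(\A)/{\rm SO}_{N-1}(\R)K_H$, for a small level $K_H$. Let $\varrho$ and $\varrho_Z$ be the products of defining functions of all boundary hypersurfaces of $\overline X$, and of those in $Z$. Take $h$ in a Siegel set of $H(\A)$, with diagonal part $(a_1,\dots,a_{N-1})$. Inserting $a_N=1$ according to its size, we see that $h$ lies in a Siegel set of $\GL_N$ for a Borel subgroup containing the standard one of $H$. The maximal parabolic subgroups containing such a Borel subgroup are $H(\Q)$-conjugate to elements of $\mathcal Q$. It follows that
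\begin{equation}\label{E:proper}
\varrho_Z(h)\ll\|h\|^{-c},\qquad\varrho(h)\gg\|h\|^{-c'}
\end{equation}
for some $c,c'>0$. In particular $Y\to\overline X\smallsetminus Z$ is proper, and so $H^\bullet(\overline X,Z;V)$ maps to $H^\bullet_c(Y,V)$.

Let $V'$ be the coefficient module of $B$. By the branching law, the interlacing condition says that there is a non-zero $H$-map $V\otimes V'\to\det^{N-2}$. Also $b_N+b_{N-1}=\dim Y$. Cup product and integration against $|\det|^{N-2}$, multiplied by the volume of $K_H$, give a pairing
\[
\langle\ ,\ \rangle:H^{b_N}(\overline X,Z;V)\times H^{b_{N-1}}(\mathcal S_{N-1},V')\longrightarrow\Q.
\]
Pairing with the classes $\eta=\Eis_B^*(\phi')$ defines $H(\Q_p)$-maps into the contragredient of $I(B)_p(N-2)$. Hence
\begin{equation}\label{E:invariant}
\langle\fz x,\eta\rangle=\langle x,\eta\rangle.
\end{equation}

\emph{Step 3. Independence of the lift.}
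We show that $\fz$ is locally nilpotent on $H^\bullet(Z,V_\C)[A]$. By the Mayer--Vietoris spectral sequence, it suffices to treat an intersection $Z'$ of some of the $Z_Q$. Fix one of these $Q$. At each level, $Z'$ is a union of components of the closed face of a parabolic subgroup $P'\subset Q$. So the cohomology of $Z'$ is a quotient of that of the face.

The cohomology of the face is induced from that of the Levi subgroup of $P'$. By \cite{Franke} and \cite{JS}, a constituent of the latter contributes to the $[A]$-part only if its normalized cuspidal support is a distribution of the $\rho(\frac{1-N}2)$ among the factors of the Levi subgroup. As a $\GL_N(\Q_p)$-module, the $[A]$-part is therefore of the kind considered in (\ref{E:kill}). A section that vanishes on $Q(\Q_p)H(\Q_p)$ restricts to zero on $Z'$. This proves the nilpotence.

Call a class in $H^{b_N}(X,V_\C)[A]$ \emph{liftable} if it comes from $H^{b_N}(\overline X,Z;V_\C)[A]$. By (\ref{E:invariant}) and the nilpotence, its pairing with $\eta$ does not depend on the lift. Both liftability and the resulting pairing are compatible with $\Aut(\C)$.

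\emph{Step 4. The pairing as an integral.}
Call a $V$-valued form on $X$ \emph{decreasing} if each derivative of its coefficients, in charts of $\overline X$ and flat frames, is $O(\varrho^{-M_0}\varrho_Z^M)$ for some $M_0$ and all $M$. Choose a vector field $v$ on $\overline X$, tangent to all faces, with $v\varrho_Z=-\varrho_Z$ near $Z$. Let $\Phi_t$ be its flow. Near $Z$ we have $\varrho_Z\circ\Phi_t=e^{-t}\varrho_Z$, while $\varrho^{-1}\circ\Phi_t$ and the derivatives of $\Phi_t$ grow at most exponentially. So
\[
\omega\longmapsto-\int_0^\infty\Phi_t^*(\iota_v\omega)\,dt
\]
is a contracting homotopy on germs along $Z$ of decreasing forms.

Thus for a closed decreasing form $\omega$ there is a decreasing $\beta$ such that $\omega-d\beta$ vanishes near $Z$. The class of $\omega-d\beta$ in $H^\bullet(\overline X,Z;V_\C)$ does not depend on $\beta$, so it is compatible with the Hecke operators. By (\ref{E:proper}), decreasing forms decay rapidly on $Y$. By Stokes' theorem, the pairing of this class with $\eta$ is the integral of $\omega$ against the automorphic representative of $\eta$.

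Let $\phi\in I(A)_f$ be $K$-fixed, and let $\omega$ be the automorphic representative of $\Eis_A^*(\fz^j\phi)$. Apply (\ref{E:kill}) to the constant terms of its finitely many coefficients. For large $j$, their constant terms along each $Q\in\mathcal Q$ vanish at all $g$ with $g_p\in Q(\Q_p)H(\Q_p)$. An automorphic form minus its constant term along a maximal parabolic subgroup decays rapidly in the corresponding simple root \cite[\S\,I.2.10]{MW95}. Hence $\omega$ is decreasing, and $\Eis_A^*(\fz^j\phi)$ is liftable.

The constant terms along the upper triangular $Q$ vanish on the mirabolic subgroup. So on that subgroup the coefficients of $\omega$ have the same Fourier expansion in Whittaker functions as cusp forms do. The Rankin--Selberg integral is entire, and it unfolds in the usual way when the real part of the variable is large. We evaluate it at $|\det|^{N-2}$. Whenever $\Eis_A^*(\phi)$ is liftable, we obtain
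\begin{equation}\label{E:unfold}
\langle\Eis_A^*(\phi),\Eis_B^*(\phi')\rangle=C_\infty\cdot L(0,A\times B)\cdot Z_S^\circ(W_\phi,W_{\phi'}).
\end{equation}
Here $C_\infty$ is the archimedean modular symbol evaluated on the generators. The factor $Z_S^\circ$ is the product over $S$ of the local zeta integrals divided by the local $L$-factors. We have replaced $\fz^j\phi$ by $\phi$, which is allowed because $Z_S^\circ$ has the same invariance (\ref{E:invariant}) as the pairing.

\emph{Step 5. Conclusion.}
Jin, Liu and Sun \cite[Theorem 1.6(b)]{JLS25} prove that the normalized archimedean modular symbol is non-zero for all generic cohomological representations with balanced coefficients and compatible signs. At $|\det|^m$, compatibility means that the product of the two signs is $(-1)^{m+N}$; compare \cite[\S\,2.2]{Chen}. This holds here, since $m=N-2$. The archimedean $L$-factor is finite at our point. So $C_\infty\in\C^\times$.

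The local $L$-factors generate the ideals of local integrals \cite[\S\,9]{JPSS}. We may therefore choose $\phi$ and $\phi'$ with $Z_S^\circ\neq0$. Replacing $\phi$ by $\fz^j\phi$, we may also assume that $\Eis^*_A(\phi)$ is liftable. The local integrals are Laurent series whose coefficients are finite sums. Since $d_N={\rm diag}(u_\sigma^{-1}d_{N-1},1)$, a change of variable gives
\[
\sigma\bigl(G(\omega_B)Z_S^\circ(W,W')\bigr)=G({}^\sigma\omega_B)Z_S^\circ(t_\sigma W,t_\sigma W').
\]
The theorem follows on applying $\sigma$ to (\ref{E:unfold}) and using Lemma \ref{L:pA}.
\end{proof}

\subsection{Non-vanishing of central values}

The \emph{core} of a block is its innermost member. A block is \emph{$R$-sparse} if each member other than the core contains the $R$-neighbourhood of $0$ and of the next smaller member. Two blocks $\pi,\tau$ are \emph{separated at $p$} if no element of the support of $\pi_p$ is an unramified twist of an element of the support of $\tau_p$ or $\tau_p^\vee$.

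\begin{prop}\label{P:nonvanishing}
Let $\mathcal F$ be a non-empty finite set of blocks, $S_0$ a non-empty finite set of odd primes, and $R>0$. Let $\Delta$ be a segment with integral endpoints, or an integer with a sign. There is an $R$-sparse block $\Psi$ with core $\Delta$ such that, for all $\tau\in\mathcal F$:
\begin{enumerate}
\item $\Psi$ and $\tau$ are separated at every prime in $S_0$;
\item $L(0,\tau\times\Psi)\neq0$ if $(\tau,\Psi)$ is critical.
\end{enumerate}
\end{prop}

The rank of $\Psi$ is allowed to be large. We globalize by Poincar\'e series, as in \cite{PSP}. The use of weak approximation in Step 3 goes back to Harris and Li \cite{HL}.

\begin{proof}
\emph{Step 1. The data.}
Let $\rho$ run over the unitary twists $\rho'(-c(\rho'))$ of the cuspidal constituents $\rho'$ of the blocks in $\mathcal F$. Choose an even Dirichlet character $\chi$ that is highly ramified at each prime in $S_0$.

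If $\Delta=[a,b]$, put $\E=\K$. Let $\mu$ be a unitary Hecke character of $\K$, unramified outside $2$, with $\mu_\infty=(z/\bar z)^{(b-a-1)/2}$. If $\Delta$ is a point, put $\E=\Q$, and let $\mu$ be either trivial or the quadratic character of $\K/\Q$. Let $\Lambda=\boxplus_i\Lambda_i$ be the sum of the distinct cuspidal constituents of the representations $(\rho\otimes\chi)_\E\otimes\mu$, where the subscript denotes base change \cite{AC}. Let $m$ be the rank of $\Lambda$. In the second case $m$ does not depend on $\mu$, and we choose $\mu$ so that $\mu_\infty\sgn^m|\ |^\Delta$ has the prescribed sign. Since $\chi$ is highly ramified, no $\Lambda_i$ is the conjugate dual of a $\Lambda_j$, even up to a twist unramified at $S_0$.

Let $\bG={\rm U}(m,m)$ in the first case and $\bG=\Sp_{2m}$ in the second. Let $\mathbf P$ be the Siegel parabolic subgroup. Let $\Omega$ be the Weil representation on $\mathcal S(\A_\E^m)$, with theta series $\Theta(g,\Phi)$. The Levi subgroup acts by
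\[
\Omega(h)\Phi(\xi)=\gamma(\det h)\,|\det h|_\E^{1/2}\,\Phi(\xi h).
\]
Here $\gamma$ is a splitting character unramified outside $2$, or the Weil factor. Let $\mathcal I=\Ind_{\mathbf P}^\bG(\gamma^{-1}\Lambda)$, and let $\mathcal E(g,F)$ be its Eisenstein series, which is holomorphic at this unitary point. In the symplectic case $\Omega$ and $\mathcal I$ are representations of the metaplectic cover. In both cases $\Theta\cdot\mathcal E$ is a function on $\bG(\Q)\backslash\bG(\A)$.

\emph{Step 2. A local decomposition.}
Let $v$ be a place. On $L^2(\E_v^m)$ the group $\mathbf P(\Q_v)$ acts with one orbit of full measure. The stabilizer of $(0,\dots,0,1)$ is the product of the mirabolic subgroup of $\GL_m(\E_v)$ and the unipotent radical. The restriction of the unitary generic representation $\Lambda_v$ to the mirabolic subgroup is unitarily induced from a generic character \cite{JS,Bernstein,Baruch}. Induction in stages gives an isomorphism of unitary representations
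\begin{equation}\label{E:L2}
\Omega_v\,\widehat\otimes\,\mathcal I_v\cong L^2(\mathbf N(\Q_v)\backslash\bG(\Q_v),\psi_{\mathbf N}),
\end{equation}
where $\mathbf N$ is a maximal unipotent subgroup and $\psi_{\mathbf N}$ is generic. For $v=p\in S_0$ this space has non-zero $\bG(\Z_p)$-fixed vectors. For $v=\infty$ it contains every $\psi_{\mathbf N}$-generic discrete series \cite[Chapter 15]{Wallach}, and each discrete series $L$-packet contains one of these.

Choose such a discrete series $\mathcal D$, with infinitesimal character $\pm(e_1,e_2,\dots)$ where $0<e_1<e_2<\cdots$. In the unitary case take $e_j\in\frac12+\Z$, with $e_1=\frac12$ and all differences large, and fix the overall sign so that $\mathcal D^\vee$ has parameter $\bigoplus_j(z/\bar z)^{e_j}$. In the symplectic case take $e_j\in\Z$, with $e_1$ and all differences large. In both cases the parameter is far from all walls. By \cite{TV}, the $K$-finite matrix coefficients of $\mathcal D$ are then $O(\|g\|^{-M})$, with $M$ as large as we wish. The exponents of growth of $\mathcal E$, and of $\Theta$ summed absolutely, do not depend on $\mathcal D$. So we may assume that all integrals below converge absolutely.

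Put $T=S_0\cup\{\infty\}$. Let $\alpha$ be the function on $\bG(\Q_T)$ obtained by multiplying the complex conjugate of a $K$-finite diagonal matrix coefficient of $\mathcal D$ by the characteristic functions of the $\bG(\Z_p)$. By (\ref{E:L2}), there are $K$-finite $\Phi_T$ and $F_T$ with $\alpha\cdot(\Phi_T\otimes F_T)\neq0$.

\emph{Step 3. A cusp form with non-zero period.}
We claim that, for suitable data $\Phi^T$ and $F^T$ outside $T$,
\begin{equation}\label{E:alpha}
\int_{\bG(\Q_T)}\alpha(x)\,\Theta(x,\Phi)\,\mathcal E(x,F)\,dx\neq0.
\end{equation}
Suppose not. Let $\Phi^T$ run over the characteristic functions of shrinking neighbourhoods of a point $\xi\in\E^m$, and translate $F^T$. By dominated convergence,
\[
\int_{\bG(\Q_T)}\alpha(x)\,(\Omega(x)\Phi_T)(\xi)\,\mathcal E(gx,F)\,dx=0
\]
for all $\xi\in\E^m$ and all $g$ with trivial components at $T$. By weak approximation and continuity, this holds for all $\xi\in\E_T^m$ and all adelic $g$. Now take the constant term along $\mathbf P$ in the variable $g$. The constant term of $\mathcal E$ is $F$ plus terms that involve the conjugate dual of some $\Lambda_j$. Those terms have a different cuspidal support, so we may replace $\mathcal E(gx,F)$ by $F(gx)$. This says that $\alpha\cdot(\Phi_T\otimes F_T)=0$, a contradiction.

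Let $K'$ be a small compact open subgroup outside $T$. The Poincar\'e series of $\alpha\otimes\mathbf 1_{K'}$ is a cusp form, since $\mathcal D$ is integrable \cite[\S\,9]{Borel}. Its integral against $\Theta\cdot\mathcal E$ is a non-zero multiple of (\ref{E:alpha}). Hence some irreducible cuspidal representation $\Xi$ of $\bG(\A)$, unramified at $S_0$ and with $\Xi_\infty=\mathcal D^\vee$, pairs non-trivially with $\Theta\cdot\mathcal E$.

\emph{Step 4. The $L$-value.}
We use the integral representation for $\bG\times\GL_m$; see \cite{GRS98}, \cite{BAS} and \cite[Chapter 3]{GRS11}. It unfolds to the Whittaker coefficients of $\Xi$ and $\Lambda$, using only the cuspidality of $\Xi$. For factorizable data and large $S$ it gives
\begin{equation}\label{E:GRS}
\int_{\bG(\Q)\backslash\bG(\A)}\varphi(g)\,\Theta(g,\Phi)\,\mathcal E(g,F_s)\,dg=\frac{L^S(s+\frac12,\Xi\times\Lambda)}{L^S(2s+1,\Lambda,\mathbf r)}\prod_{v\in S}Z_v(s),
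\end{equation}
where $\mathbf r$ is an Asai representation or the symmetric square. In particular $\Xi$ is globally generic.

Let $\Sigma$ be the strong lift of $\Xi$ to $\GL_{2m}(\A_\K)$ or $\GL_{2m+1}(\A)$ \cite{KK,CKPSS}. It is an isobaric sum of conjugate self-dual, respectively self-dual, cuspidal representations. Each of these is regular algebraic up to a twist, so it is tempered everywhere by \cite[Theorem 1.2]{Caraiani}, after a quadratic base change in the second case. The non-tempered exponents of a generic $\Xi_v$ would reappear in its lift. Hence $\Xi$ is tempered everywhere.

The local integral $Z_v(s)$ is taken over $\mathbf N\backslash\bG$. Its integrand is the product of a Whittaker function of $\Xi_v$, of $\Omega(g)\Phi_v(0,\dots,0,1)$, and of $F_{s,v}$ in the Whittaker model of $\Lambda_v$. In Iwasawa coordinates it vanishes or decays rapidly outside $|a_1|\ll\dots\ll|a_m|\ll1$. In that region, with the Jacobian included, it is $O(|\det a|_\E^{{\rm Re}(s)+1/2-\vartheta})$ for some $\vartheta<\frac12$. This follows from the temperedness of $\Xi_v$ and the bound of \cite{JS} for the exponents of $\Lambda_v$. So $Z_v(s)$ is holomorphic at $0$.

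The denominator in (\ref{E:GRS}) does not vanish at $s=0$ \cite[Theorem 5.1]{Shahidi}. We conclude that $L^S(\frac12,\Sigma\times\Lambda)\neq0$. Each factor $L^S(s,\Sigma\times\Lambda_i)$ is holomorphic at $\frac12$, so none of them vanishes there.

Let $\Psi$ be the automorphic induction of $\Sigma\otimes\mu$ from $\E$ to $\Q$, twisted by $\chi|\ |^c$, where $c$ is the midpoint of $\Delta$. It is a block with core $\Delta$, and it is $R$-sparse if the $e_j$ were chosen far enough apart. At $p\in S_0$ it is an unramified representation twisted by $\chi_p$, which gives (1). We have just proved (2) for central pairs, and for the other pairs it is automatic.
\end{proof}

\section{Proof of main results}\label{S:proof}

\subsection{Blocks of CM type}

A \emph{CM block} is a block whose constituents are algebraic Hecke characters of $\Q$ or are induced from algebraic Hecke characters of $\K$. A \emph{model} of a block $\pi$ is a CM block with the same archimedean component. Every block has a model unramified outside $2$, because $\K$ has Hecke characters unramified outside $2$ of every infinity type.

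A CM block $\pi$ has a regular pure motive $M(\pi)$ for absolute Hodge cycles, with the same $L$-function, and $\delta(M(\pi))=\delta(\pi)$. Motives of Hecke characters are compatible with duals and tensor products \cite{Schappacher}.

\begin{lemma}\label{L:CM}
Let $(\pi,\tau)$ be a critical pair of CM blocks.
\begin{enumerate}
\item If $L(0,\pi\times\tau)\neq0$, then $L(0,\pi\times\tau)=f_{\pi,\tau}(X_{M(\pi)})\,f_{\tau,\pi}(X_{M(\tau)})$ in $\cP$.
\item For a prime $p$, we have $L(0,(\pi\otimes\chi)\times\tau)\neq0$ for all but finitely many even Dirichlet characters $\chi$ of $p$-power conductor.
\end{enumerate}
\end{lemma}

\begin{proof}
The motive $M(\pi)\otimes M(\tau)$ is a sum of critical motives attached to Hecke characters of $\K$ and of $\Q$. Deligne's conjecture holds for these \cite{Blasius,Deligne}, so (1) follows from (\ref{E:Yoshida}). In (2) only central values matter. They are products of central values of twists of finitely many fixed holomorphic newforms. By Rohrlich's theorem \cite{Rohrlich}, such a value vanishes for only finitely many $\chi$ of $p$-power conductor.
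\end{proof}

\subsection{Auxiliary lemmas}

A \emph{configuration} is a pair $(A,B)$ of nested sequences such that $(A,B)$ or $(B,A)$ satisfies the hypotheses of Theorem \ref{T:RS}. We call $A$ the first side and $B$ the second. On one line we draw the chain of $A$ and the reflection of the chain of $B$. The interlacing condition says that together they form an \emph{alternating chain}. This means a nested family whose members come alternately from the two sides and whose innermost member is a point. The side containing the outermost segment has the larger rank. The sign condition is automatic unless $A$ and $B$ have three points in all. In that case it is the sign condition for criticality.

Let $\pi\in A$, and let $\eps_\pi$ be its sign $\eps_a$ in (\ref{E:pA}). Put $e=0$ if $A$ has the larger rank, and $e=1$ otherwise. For another block $\Psi$ of $A$, put $\widetilde\Psi=\Psi^\vee(1)$ if $\Psi$ comes after $\pi$, and $\widetilde\Psi=\Psi^\vee$ if it comes before. The pair $(\pi,\widetilde\Psi)$ is critical and not central.

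\begin{lemma}\label{L:types}
In $\cY(\pi)$ we have
\[
\prod_{\Psi\in B}f_{\pi,\Psi}={\det}^e\cdot f_\BW^{\eps_\pi}\cdot\prod_{\Psi\in A\smallsetminus\pi}f_{\pi,\widetilde\Psi}.
\]
\end{lemma}

\begin{proof}
We compare types using (\ref{E:type}). The polynomial $f_\BW^{\eps_\pi}$ has $a_i=n-i$ and $k^++k^-=n-1$. So on the right, $a_i$ is $e$ plus the number of exponents of $A$ below $x_i$. On the left it is the number of reflected exponents of $B$ below $x_i$. These agree by interlacing. On both sides $k^++k^-$ is the rank of $B$.

If $n$ is odd, then $k^+-k^-$ is now determined by $\sum a_i=k^+d^++k^-d^-$. Let $n$ be even. On the left, $k^+-k^-$ is the common sign $\eps$ if $B$ has odd rank, and $0$ otherwise. On the right it is $\eps_\pi+\sum\eps(\widetilde\Psi)$, summed over the blocks of odd rank in $A$. This expression is unchanged when $\pi$ is moved past such a block. With $\pi$ in first place, it is $\eps$, $0$ or $\eps$ according as $A$ has $0$, $1$ or $2$ points. So the two sides agree.
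\end{proof}

We shall build configurations by the following \emph{completion}. Fix a finite set $S_0$ of odd primes and a large number $R$.
\begin{enumerate}
\item[(C1)] Start from an alternating chain, the \emph{inner chain}. It is made from the members of one or two given blocks and from some extra members.
\item[(C2)] For each extra member in turn, choose by Proposition \ref{P:nonvanishing} an $R$-sparse block, on the appropriate side, whose core is drawn as that member. Require that its other segments contain the $R$-neighbourhood of everything drawn so far. Require also that it be separated at $S_0$ from all earlier blocks, and have non-zero $L$-value against the earlier blocks on the opposite side.
\item[(C3)] Outside the inner chain, consecutive segments are now at distance at least $R/2$. Whenever two of them lie on the same side, insert a CM block of rank $2$ on the other side. Its segment is obtained by moving the endpoints of the outer one inwards by at most $R/4$. If desired, add one more outermost CM block, to decide which side is larger.
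\end{enumerate}
In (C3) we choose the midpoints, as drawn, to be integral on the first side and non-integral on the second. We also choose them different from the midpoints of the blocks in (C1) and (C2). This is possible if $R$ is large compared with the number of those blocks. Then no pair of opposite blocks involving a block of (C3) is central. We take the blocks of (C3) unramified outside $2$, and twist them in turn by Dirichlet characters, so that each is separated at $S_0$ from all earlier blocks.

The requirements may be imposed with respect to any larger finite set of blocks. So the same added blocks can serve for several choices of the given ones. By separation, the last condition in the definition of a nested sequence holds. For the same reason, disjointness at a prime of $S_0$ needs to be checked only between the given blocks.

\subsection{Relative periods}

Let $\pi$ and $\pi'$ be blocks of rank $n\geq2$ with $\pi_\infty=\pi'_\infty$. We call $\Psi$ an \emph{$R$-test block} for $(\pi,\pi')$ if:
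\begin{itemize}
\item it is $R$-sparse, and there is an odd prime at which it is separated from $\pi$ and $\pi'$;
\item $(\pi,\Psi)$ is critical and $L(0,\pi\times\Psi)\,L(0,\pi'\times\Psi)\neq0$.
\end{itemize}
By Proposition \ref{P:nonvanishing}, for every large $R$ and every generator $f$ of $\cY(\pi)$ there is an $R$-test block with $f_{\pi,\Psi}=f\cdot\det^j$ for some $j$. Put
\[
\ell(\Psi)=\frac{L(0,\pi\times\Psi)}{L(0,\pi'\times\Psi)},\qquad g=\frac{G(\omega_\pi)}{G(\omega_{\pi'})},\qquad q(\eps)=\frac{p(\pi,\eps)}{p(\pi',\eps)}.
\]

\begin{prop}\label{P:relative}
There is a unique homomorphism $\lambda=\lambda_{\pi,\pi'}:\cY(\pi)\to\cP$ such that $\lambda(\det)=g$ and such that, for $R$ large enough,
\[
\ell(\Psi)=\lambda(f_{\pi,\Psi})\quad\text{for every $R$-test block }\Psi.
\]
It satisfies $\lambda(f_\BW^\eps)=q(\eps)$.
\end{prop}

\begin{proof}
Uniqueness follows from the existence of test blocks. For existence, let $(A,B)$ be a configuration with $\pi\in A$ and $L(0,A\times B)\neq0$. Suppose that both properties persist when $\pi$ is replaced by $\pi'$. By Theorem \ref{T:RS}, all conjugates of all the $L$-values involved are non-zero, so they define elements of $\cP$. Divide the identity of that theorem for $\pi$ by the one for $\pi'$. The archimedean constant cancels, and so do all terms not involving $\pi$.

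Consider the terms of (\ref{E:pA}). A block $\Psi$ after $\pi$ contributes $\ell(\widetilde\Psi)$ to the quotient. A block $\Psi$ before $\pi$ contributes
\[
g^{{\rm rank}\,\Psi}\cdot\frac{L(1,\Psi\times\pi^\vee)}{L(1,\Psi\times\pi'^\vee)},
\]
which is again $\ell(\widetilde\Psi)$ by (\ref{E:FE}). Therefore
\begin{equation}\label{E:basic}
\prod_{\Psi\in B}\ell(\Psi)=g^e\cdot q(\eps_\pi)\cdot\prod_{\Psi\in A\smallsetminus\pi}\ell(\widetilde\Psi).
\end{equation}
Let $\ell^\circ(\Psi)$ be $\ell(\Psi)$ divided by one factor $g$ for each segment of $\Psi$ in position $0$. Outside the largest segment of $\pi$, the second side has $e$ more segments than the first. So (\ref{E:basic}) becomes
\begin{equation}\label{E:basic2}
\prod_{\Psi\in B}\ell^\circ(\Psi)=q(\eps_\pi)\cdot\prod_{\Psi\in A\smallsetminus\pi}\ell^\circ(\widetilde\Psi).
\end{equation}

\emph{Step 1. The standard inner chain.}
Add to the members of $\pi$ the following members on the second side. Take one segment in each of the positions $1,\dots,r-1$, for instance the $i$-th segment of $\pi$ shortened by $\frac12$ at each end. If $n$ is even, take also a point of sign $\eps$ inside the last segment of $\pi$; then $\eps_\pi=\eps$. If $n$ is odd, take instead two points inside the last segment, one on each side of the point of $\pi$, with the opposite signs that criticality prescribes.

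\emph{Step 2. The blocks of \emph{(C3)} can be discarded.}
Fix one completion $(A_0,B_0)$ of a standard inner chain, with $S_0=\{3\}$ and with $A_0$ the larger side. Call a CM block $\theta$ of rank $2$ \emph{negligible} if:
\begin{itemize}
\item its reflected segment contains the whole configuration in its interior;
\item it forms no central pair with a block of $A_0$;
\item it is separated at $3$ from $\pi'$ and from all blocks of $A_0$ and $B_0$.
\end{itemize}
We may then add $\theta$ to $B_0$. Comparing (\ref{E:basic2}) before and after gives $\ell^\circ(\theta)=1$.

The completions below have at most $n+2$ blocks before stage (C3). Fix $R$ large in terms of $n$ and $(A_0,B_0)$, and let $S_0$ always contain $3$. Negligibility excludes only a bounded number of midpoints. So in (C3) we can arrange that $\theta$ is negligible if it lies on the second side, and that $\widetilde\theta$ is negligible if it lies on the first. These blocks then drop out of (\ref{E:basic2}).

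\emph{Step 3. Exchange.}
Let $\Psi$ be an $R$-test block whose core is a point, or a segment in a position $1\leq i\leq r-1$. Its other segments are in position $0$. Its core can be used as the corresponding member of a standard inner chain. Then $\Psi$ can be used as the first block of (C2), provided that $S_0$ contains a prime at which it is separated from $\pi$ and $\pi'$.

Let $\Psi'$ be another $R$-test block whose core has the same position, or the same sign. We can choose the remaining blocks of (C2) to be the same for $\Psi$ and $\Psi'$. Comparing the two relations (\ref{E:basic2}) gives $\ell^\circ(\Psi)=\ell^\circ(\Psi')$. Define $\lambda(f_i)$ and $\lambda(f^\pm)$ to be these common values, and put $\lambda(\det)=g$. Relation (\ref{E:basic2}) for the standard inner chain now reads $\lambda(f_\BW^\eps)=q(\eps)$.

\emph{Step 4. The positions $0$ and $r$.}
Suppose that the core of the test block $\Psi$ is a segment in position $0$. Add it to the standard inner chain, on the second side. Then (\ref{E:basic2}) gives $\ell^\circ(\Psi)=1$, as required.

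Suppose that it is a segment in position $r$. Use it in place of the point or points of the standard inner chain. For odd $n$, (\ref{E:basic2}) gives $\ell^\circ(\Psi)=\lambda(f^+f^-)$ at once. For even $n$, add an integral point inside this segment, on the first side, and let $\Psi_1$ be its block. Whichever of $\pi$ and $\Psi_1$ comes first, we have $\eps(\widetilde\Psi_1)=-\eps_\pi$. If $\Psi_1$ is taken sparse enough, then $\widetilde\Psi_1$ is an $R$-test block. So
\[
\lambda(f_1\cdots f_{r-1})\cdot\ell^\circ(\Psi)=q(\eps_\pi)\cdot\lambda(f^{-\eps_\pi}).
\]
Again $\ell^\circ(\Psi)=\lambda(f^+f^-)=\lambda(f_r)$.
\end{proof}

We record the formal properties of $\lambda$. Each is checked on $\det$ and on the polynomials $f_{\pi,\Psi}$ of sufficiently sparse test blocks, which is enough.

\begin{lemma}\label{L:formal}
Let $\pi,\pi',\pi''$ be blocks of rank $n\geq2$ with the same archimedean component.
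\begin{enumerate}
\item $\lambda_{\pi,\pi''}=\lambda_{\pi,\pi'}\lambda_{\pi',\pi''}$, and $\lambda$ is compatible with Galois conjugation.
\item If $\pi$ and $\pi'$ are CM blocks, then $\lambda_{\pi,\pi'}(f)=f(X_{M(\pi)})/f(X_{M(\pi')})$.
\item $\lambda_{\pi^\vee,\pi'^\vee}(f^\vee)=g^{-k^+-k^-}\lambda_{\pi,\pi'}(f)$.
\item Let $\xi$ be an algebraic Hecke character. Then $\lambda_{\pi\otimes\xi,\pi'\otimes\xi}(f)$ equals $\lambda_{\pi,\pi'}(f)$ if $\eps(\xi)=1$. It equals $\lambda_{\pi,\pi'}(f^\vee)$ if $\eps(\xi)=-1$ and $n$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Proposition \ref{P:nonvanishing} gives test blocks common to the three pairs, and conjugates of test blocks are test blocks.

For (2), let $f$ be a generator. By Lemma \ref{L:CM}(2), there is a CM test block $\Psi$ with a single member and with $f_{\pi,\Psi}=f$. Now apply Lemma \ref{L:CM}(1) to $(\pi,\Psi)$ and $(\pi',\Psi)$.

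For (3), let $\Psi$ be a test block for $(\pi,\pi')$. Then $\Psi^\vee(1)$ is one for $(\pi^\vee,\pi'^\vee)$, and its polynomial is $f_{\pi,\Psi}^\vee$. The rank of $\Psi$ is $k^++k^-$, so the assertion follows from (\ref{E:FE}).

For (4), use the test block $\Psi\otimes\xi^{-1}$. If $\Psi$ is separated from $\pi,\pi',\pi\otimes\xi^2$, $\pi'\otimes\xi^2$ at an odd prime, then $\Psi\otimes\xi^{-1}$ is separated from $\pi\otimes\xi$ and $\pi'\otimes\xi$ there.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem \ref{T:main}]
A block $\pi$ of rank $1$ is a CM block, and we put $f(\pi)=f(X_{M(\pi)})$. For a block $\pi$ of rank $n\geq2$, choose a model $\pi'$ and define
\begin{equation}\label{E:definition}
f(\pi)=\lambda_{\pi,\pi'}(f)\cdot f(X_{M(\pi')})\in\cP.
\end{equation}
By Lemma \ref{L:formal}(1) and (2), this does not depend on the model and is compatible with Galois conjugation. So $f(\pi)$ is fixed by $\Gal(\overline\Q/\Q(\pi))$, and it lies in $(\Q(\pi)\otimes\C)^\times/\Q(\pi)^\times$. Since $g=\delta(\pi)/\delta(\pi')$, we have $\det(\pi)=\delta(\pi)$.

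\emph{Duality.} The block $\pi'^\vee$ is a model of $\pi^\vee$. Assertion (1) is the product of Lemma \ref{L:formal}(3) and the relation (\ref{E:motivic}) for $M(\pi')$.

\emph{Factorization.} By Proposition \ref{P:relative},
\[
\frac{p(\pi,\eps)}{f_\BW^\eps(\pi)}=\frac{p(\pi',\eps)}{f_\BW^\eps(X_{M(\pi')})}.
\]
So this element of $\cP$ is the same for all blocks with archimedean component $\pi_\infty$. In particular it is Galois invariant, and hence lies in $\C^\times/\Q^\times$. This proves (2) for $n\geq2$. For $n=1$ the period is a constant \cite[\S\,2.3]{Chen}.

\emph{Critical values.} By symmetry we may assume $n\geq n'$, where $n'$ is the rank of $\tau$. The case $n=1$ follows from Lemma \ref{L:CM}, so let $n\geq2$. There is nothing to prove if the value vanishes for all conjugates of the pair. After conjugating, we may therefore assume $L(0,\pi\times\tau)\neq0$.

We first find an odd prime $p$ such that neither $\pi_p$ nor $\pi_p(-1)$ has support contained in that of $\tau_p^\vee$. If $n>n'$, any prime will do. If $n=n'$, at most one of $\pi$ and $\pi(-1)$ has the same centre as $\tau^\vee$, and the other is excluded by its central character. Criticality shows that neither is isomorphic to $\tau^\vee$. Strong multiplicity one then gives an unramified $p$ with the required property.

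Choose a model $\tau'$ of $\tau$, with $\tau'=\tau$ if $n'=1$. By Lemma \ref{L:CM}(2) we can choose a model $\pi'$ of $\pi$ that is separated from $\tau'$ at $p$ and satisfies $L(0,\pi'\times\tau')\neq0$.

Place $\pi$ on the first side and $\tau$ on the second. We extend their members to an inner chain.
\begin{itemize}
\item If there is no point, add one inside the innermost segment, on the side opposite to it.
\item If there are two points, add a third on the same side as the innermost segment. Give it the sign opposite to that of the point already on this side. Place it at distance $\frac12$ from the point of the other side, so that the latter lies between the two. The segment joining the two points on the same side then lies in the interior of the innermost segment.
\item Finally, whenever two consecutive members of the resulting chain lie on the same side, shorten the outer one by $\frac12$ at each end and add the result on the other side.
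\end{itemize}
Complete this chain, with $S_0=\{p\}$, with the first side larger, and with respect to all four blocks $\pi,\pi',\tau,\tau'$. Take $R$ larger than the bounds of Proposition \ref{P:relative} for $(\pi,\pi')$ and $(\tau,\tau')$. We obtain two configurations with non-zero $L$-values. One contains $(\pi,\tau)$, the other contains $(\pi',\tau')$, and their other blocks are the same.

Divide the two identities of Theorem \ref{T:RS}, as in the proof of (\ref{E:basic}). This gives
\[
\frac{L(0,\pi\times\tau)}{L(0,\pi'\times\tau')}=U_\pi U_\tau,\qquad
U_\pi=g^e\cdot q(\eps_\pi)\cdot\prod_{\Psi\in A\smallsetminus\pi}\ell(\widetilde\Psi)\cdot\prod_{\Psi\in B\smallsetminus\tau}\ell(\Psi)^{-1},
\]
where $U_\tau$ is defined in the same way with the sides exchanged. All the arguments of $\ell$ here are test blocks. By Proposition \ref{P:relative} and Lemma \ref{L:types}, we have $U_\pi=\lambda_{\pi,\pi'}(f_{\pi,\tau})$. Likewise $U_\tau=\lambda_{\tau,\tau'}(f_{\tau,\pi})$ if $n'\geq2$, and $U_\tau=1$ if $n'=1$. Lemma \ref{L:CM}(1) and (\ref{E:definition}) now give
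\[
L(0,\pi\times\tau)=f_{\pi,\tau}(\pi)\cdot f_{\tau,\pi}(\tau)\quad\text{in }\cP,
\]
which is (3).

\emph{Uniqueness.} Consider a second system, with values in $\cP$, that satisfies (3) and the condition on $\det$. Let $u_\pi:\cY(\pi)\to\cP$ be its quotient by ours. Then $u_\pi(\det)=1$, and
\begin{equation}\label{E:unique}
u_\pi(f_{\pi,\tau})\,u_\tau(f_{\tau,\pi})=1\quad\text{whenever $(\pi,\tau)$ is critical and }L(0,\pi\times\tau)\neq0.
\end{equation}
So $u_\pi=1$ in rank $1$. Taking $\tau$ of rank $1$ and using Lemma \ref{L:CM}(2), we get $u_\pi=1$ for CM blocks of rank $2$.

Now let $\pi$ be any cuspidal block of rank at least $2$. Let $\pi'$ be a model, and $\Psi$ a test block with cuspidal constituents $\rho$. Apply (\ref{E:unique}) to the pairs formed by a constituent of $\pi'$ and a $\rho$. Since $f_{\rho,\pi'}=f_{\rho,\pi}$, this gives $u_\rho(f_{\rho,\pi})=1$. Applying (\ref{E:unique}) to the pairs $(\pi,\rho)$ then gives $u_\pi(f_{\pi,\Psi})=1$. Hence $u_\pi=1$.
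\end{proof}

Tensoring a motive with $M(\xi)$ multiplies its period matrix by $\delta(\xi)$. If $\eps(\xi)=-1$, it also exchanges the two groups of columns. By Lemma \ref{L:formal}(4) and (\ref{E:definition}) we obtain
\begin{equation}\label{E:twist}
f(\pi\otimes\xi)=\delta(\xi)^{\deg f}\cdot\begin{cases}f(\pi)&\text{if }\eps(\xi)=1,\\ f^\vee(\pi)&\text{if $\eps(\xi)=-1$ and $n$ is even}.\end{cases}
\end{equation}

\begin{proof}[Proof of Corollary \ref{C:one-sided}]
The blocks $\pi^\vee\otimes\xi$ and $\pi$ have the same archimedean component. The polynomial $f=f_{\pi,\tau}$ has degree $nn'/2$ and $k^++k^-=n'$. If $n$ is odd, then $n'$ is even and $f=f^\vee$. By (\ref{E:twist}) and Theorem \ref{T:main}(1),
\[
f(\pi^\vee\otimes\xi)=\delta(\xi)^{nn'/2}f^\vee(\pi^\vee)=\delta(\xi)^{nn'/2}\delta(\pi)^{-n'}f(\pi)=G(\xi^{nn'/2}\omega_\pi^{-n'})\,f(\pi).
\]
Now apply Theorem \ref{T:main}(3) to both $L$-values.
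\end{proof}

Finally we check that the known relation over $\Q$, due to \cite{Chen,JLS26,CCDR}, is a special case. It was not used above.

\begin{corollary}\label{C:Chen}
Relation \emph{(\ref{E:Chen})} holds for every regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_n(\A)$.
\end{corollary}

\begin{proof}
The block attached to $\Pi^\vee$ is $\pi^\vee(n-1)$. Put ${\sf w}=2c(\pi)-n+1$, and choose $\xi$ with $\xi_\infty(x)=x^{-\sf w}$. Then $\pi\otimes\xi$ and $\pi^\vee(n-1)$ have the same archimedean component. Let $f=f_\BW^\eps$, which has degree $d=n(n-1)/2$. By (\ref{E:twist}) and Theorem \ref{T:main}(1),
\[
f(\pi^\vee(n-1))=(2\pi\sqrt{-1})^{-{\sf w}d}G(\omega_\Pi)^{1-n}f(\pi),\qquad f(\pi\otimes\xi)=(2\pi\sqrt{-1})^{-{\sf w}d}G(\xi)^df(\pi).
\]
By Theorem \ref{T:main}(2), $p(\Pi^\vee,\eps)/p(\Pi\otimes\xi,\eps)=G(\omega_\Pi)^{1-n}G(\xi)^{-d}$. With the generators normalized as in \cite{Chen}, we have $p(\Pi\otimes\xi,\eps)=G(\xi)^dp(\Pi,\eps)$ by \cite{RS}. This gives (\ref{E:Chen}).
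\end{proof}

\section{Compatibility with Deligne's conjecture}\label{S:Deligne}

Clozel \cite{Clozel} conjectures that each cuspidal block $\pi$ has a regular pure motive $M_\pi$ with the same $L$-function and archimedean type. One also expects that $\delta(M_\pi)=\delta(\pi)$.

\begin{prop}
Assume that such motives exist for all cuspidal blocks, with $\delta(M_\pi)=\delta(\pi)$. Then Deligne's conjecture \cite[Conjecture 2.8]{Deligne} holds for all critical motives $M_\pi\otimes M_\tau$ if and only if $f(\pi)=f(X_{M_\pi})$ in $\cP$ for all $\pi$ and all $f\in\cY(\pi)$.
\end{prop}

\begin{proof}
By (\ref{E:Yoshida}), Deligne's conjecture for these motives says that the system $f\mapsto f(X_{M_\pi})$ satisfies Theorem \ref{T:main}(3). Our system satisfies it, and we proved uniqueness among systems with values in $\cP$.
\end{proof}

Under these conjectures, therefore, Theorem \ref{T:main}(1) is exactly the relation (\ref{E:motivic}) for $M_\pi$.

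\begin{thebibliography}{99}

\bibitem{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem{Baruch} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).

\bibitem{BAS} A. Ben-Artzi and D. Soudry, \emph{$L$-functions for ${\rm U}_m\times R_{E/F}\GL_n$ $(n\leq[m/2])$}, Contemp. Math. 488, 2009.

\bibitem{BD} J. Bernstein, \emph{Le ``centre'' de Bernstein} (written by P. Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem{Bernstein} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, 1984.

\bibitem{Blasius} D. Blasius, \emph{On the critical values of Hecke $L$-series}, Ann. of Math. 124 (1986).

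\bibitem{Borel} A. Borel, \emph{Introduction to automorphic forms}, Proc. Sympos. Pure Math. 9, 1966.

\bibitem{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{Caraiani} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem{CCDR} G. Castellano, S.-Y. Chen, N. Darshan and A. Raghuram, \emph{Betti--Whittaker periods under duality: variations and applications}, arXiv:2607.17617.

\bibitem{Chen} S.-Y. Chen, \emph{Period relations between the Betti--Whittaker periods for $\GL_n$ under duality}, arXiv, February 2023.

\bibitem{ChenRatios} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.

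\bibitem{Clozel} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).

\bibitem{Deligne} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, part 2, 1979.

\bibitem{Franke} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem{FS} J. Franke and J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).

\bibitem{GRS98} D. Ginzburg, S. Rallis and D. Soudry, \emph{$L$-functions for symplectic groups}, Bull. Soc. Math. France 126 (1998).

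\bibitem{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem{GH} H. Grobner and M. Harris, \emph{Whittaker periods, motivic periods, and special values of tensor product $L$-functions}, J. Inst. Math. Jussieu 15 (2016).

\bibitem{GL} H. Grobner and J. Lin, \emph{Special values of $L$-functions and the refined Gan--Gross--Prasad conjecture}, Amer. J. Math. 143 (2021).

\bibitem{HN} T. Hara and K. Namikawa, \emph{A motivic interpretation of Whittaker periods for $\GL_n$}, arXiv:2208.08716.

\bibitem{HR} G. Harder and A. Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}, Ann. of Math. Stud. 203, 2020.

\bibitem{HL} M. Harris and J.-S. Li, \emph{A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. 7 (1998).

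\bibitem{IY} A. Ichino and S. Yamana, \emph{Periods of automorphic forms: the case of $\GL_{n+1}\times\GL_n$}, Compos. Math. 151 (2015).

\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem{JLS25} Y. Jin, D. Liu and B. Sun, \emph{Archimedean period relations for Rankin--Selberg convolutions}, Adv. Math. 478 (2025), 110393; arXiv:2412.18805.

\bibitem{JLS26} Y. Jin, D. Liu and B. Sun, \emph{Betti--Whittaker periods of the contragredient representations for $\GL(n)$}, arXiv:2606.23171.

\bibitem{KK} H. Kim and M. Krishnamurthy, \emph{Stable base change lift from unitary groups to $\GL_n$}, Int. Math. Res. Pap. (2005).

\bibitem{Lin} J. Lin, \emph{Special values of automorphic $L$-functions for $\GL_n\times\GL_{n'}$ over CM fields, factorization and functoriality of arithmetic automorphic periods}, thesis, Paris, 2015.

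\bibitem{Mahnkopf} J. Mahnkopf, \emph{Cohomology of arithmetic groups, parabolic subgroups and the special values of $L$-functions on $\GL_n$}, J. Inst. Math. Jussieu 4 (2005).

\bibitem{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{PSP} D. Prasad and R. Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008).

\bibitem{RS} A. Raghuram and F. Shahidi, \emph{On certain period relations for cusp forms on $\GL_n$}, Int. Math. Res. Not. (2008).

\bibitem{Rohrlich} D. Rohrlich, \emph{$L$-functions and division towers}, Math. Ann. 281 (1988).

\bibitem{Schappacher} N. Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math. 1301, 1988.

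\bibitem{Shahidi} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem{SV} B. Speh and D. Vogan, \emph{Reducibility of generalized principal series representations}, Acta Math. 145 (1980).

\bibitem{TV} P. Trombi and V. S. Varadarajan, \emph{Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum}, Acta Math. 129 (1972).

\bibitem{Wallach} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem{Yoshida} H. Yoshida, \emph{Motives and Siegel modular forms}, Amer. J. Math. 123 (2001).

\end{thebibliography}

\end{document}
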